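\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Out}{Out}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{The number of Anosov flows on hyperbolic 3-manifolds of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on closed orientable hyperbolic 3-manifolds of volume at most $V$, the number of Anosov flows is bounded by a polynomial in the reciprocal of the systole, and that the optimal degree is comparable to $V^2$. The same holds for tight contact structures.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we bound the number of Anosov flows on a closed hyperbolic 3-manifold $M$ in terms of its volume and its systole $\sys(M)$, the length of its shortest closed geodesic. The bound is sharp up to a constant in the exponent. All manifolds are orientable.

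\begin{theorem}\label{main}
There are absolute constants $c,C,V_0>0$ with the following properties.
\begin{enumerate}
\item For every $V$ there is a constant $K$ such that every closed hyperbolic 3-manifold $M$ of volume at most $V$ carries at most
\[K\,\sys(M)^{-CV^2}\]
Anosov flows, up to orbit equivalence isotopic to the identity.
\item For every $V\ge V_0$ there are closed hyperbolic 3-manifolds $M$ of volume at most $V$ and arbitrarily small systole that carry at least
\[\sys(M)^{-cV^2}\]
Anosov flows, no two of which are orbit equivalent.
\end{enumerate}
Both statements also hold for isotopy classes of tight contact structures.
\end{theorem}

Here contact structures are cooriented, and we count both the positive and the negative ones.

How many Anosov flows a 3-manifold can carry is an old question. B\'eguin--Bonatti--Yu \cite{BBY} found toroidal manifolds with arbitrarily many. Bowden--Mann \cite{BM} found hyperbolic ones, answering a problem of Christy from Kirby's list. In the other direction, Gabai--Li \cite{GL} and Bowden--Colin \cite{BC} recently proved that a closed hyperbolic 3-manifold carries only finitely many. The corresponding theorem for tight contact structures is due to Colin--Giroux--Honda \cite{CGH}.

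These finiteness theorems treat one manifold at a time. A volume bound allows infinitely many manifolds, which arise by Dehn filling. The upper bound in Theorem \ref{main} comes from the following uniform statement about fillings. We write $|\mu|$ for the length of a slope on a fixed cusp cross-section.

\begin{theorem}\label{filling}
There is an absolute constant $C$ with the following property. For every cusped hyperbolic 3-manifold $N$ of finite volume there are $K$ and $L_0$ such that, if the slopes $\mu_1,\dots,\mu_r$ all have length at least $L_0$, then the closed manifold $N(\mu_1,\dots,\mu_r)$ carries at most
\[K\,\big(|\mu_1|\cdots|\mu_r|\big)^{C\vol(N)}\]
tight contact structures up to isotopy.
\end{theorem}

The examples for Theorem \ref{main}(2) show that the exponent must grow linearly with $\vol(N)$. They also show that no bound in terms of a triangulation can be simply exponential.

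\begin{theorem}\label{tets}
There is $c>0$ such that, for every large $t$, some closed hyperbolic 3-manifold with a triangulation by at most $t$ tetrahedra carries at least $2^{ct^2}$ Anosov flows, no two of which are orbit equivalent.
\end{theorem}

\subsection*{Comments about the general case}
Our upper bound does not cover pseudo-Anosov flows with singular orbits, or flows on toroidal manifolds. The constants $K$ are not explicit. Theorem \ref{main}(1) uses the results of \cite{BC,CGH} and does not give a new proof of them.

\subsection*{Relationship to other works}
Bowden--Colin \cite{BC} show that an Anosov flow on a hyperbolic manifold is determined by its two contact structures. This is how we pass from contact structures to flows. The strategy of maximizing the twisting of a Legendrian 1-skeleton and studying the spirals that remain is that of Colin--Giroux--Honda \cite{CGH}. We add to it a treatment of boundary slopes of unbounded length, an index formula, and a count whose exponent depends only on the volume.

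Tight contact structures have been classified on many fillings of particular manifolds; see for example \cite{CM,MN}. We know of no earlier polynomial bound for a general cusped manifold.

Our examples develop those of Bowden--Mann \cite{BM}, who perform surgery on fiberwise covers of a geodesic flow. We introduce cone points to make the degree of the cover independent of the genus, and we use a pigeonhole argument to put a definite fraction of all the covers on one manifold.

\subsection*{Idea of the Proof}
Let $\xi$ be a tight contact structure on a long filling of $N$. In Section \ref{sec:normal} we make the filling cores and the edges of the Epstein--Penner decomposition Legendrian, with as little twisting as possible. Up to a small error, the dividing curves on the polyhedra then follow the boundaries of normal disks. This gives a vector $w$ that approximately solves the matching equations.

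In Section \ref{sec:index} we show that the Euler characteristic of a normal surface built from these disks is determined by its boundary. In Section \ref{sec:weights} we deduce that no such surface has boundary on the long meridians. Cramer's rule then bounds $w$, apart from peripheral tori, by a polynomial in the lengths of the meridians.

In Section \ref{sec:count} we transfer this bound to a Heegaard diagram of size comparable to the volume, and count the contact structures compatible with it. The examples are in Section \ref{sec:examples}.

The exponent $V^2$ has the same origin in both bounds. There are about $V$ short geodesics, whose filling coefficients multiply to give the range of one integer parameter, and there are about $V$ such parameters.

\section{Preliminaries}

\subsection{Anosov flows}
See \cite{book} for background. An Anosov flow with orientable invariant foliations is tangent to a positive and a negative tight contact structure $\xi_+,\xi_-$ \cite{ET,Mi}.

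\begin{theorem}[Bowden--Colin \cite{BC}, Theorem 1.2]\label{BCthm}
If two such flows on a closed hyperbolic 3-manifold have isotopic structures $\xi_+$ and isotopic structures $\xi_-$, then they are orbit equivalent by a homeomorphism isotopic to the identity.
\end{theorem}

Anosov flows on hyperbolic manifolds are transitive, so the following applies to them.

\begin{theorem}[Barthelm\'e--Tsang--Zung \cite{BTZ}, Proposition 2.6]\label{cover}
If the lifts of two transitive flows to a finite cover are orbit equivalent by a homeomorphism isotopic to the identity, then so are the flows.
\end{theorem}

Let $K$ be a periodic orbit of a transitive Anosov flow with orientable foliations. Let $m_K$ be its meridian and $d_K$ the longitude given by its stable leaf. Fried surgery \cite{Fr} produces a flow on the filling with slope $m_K+jd_K$, without changing the orbits in the complement of $K$. By Shannon \cite{Sh} it is orbit equivalent to a smooth Anosov flow. Geodesic flows in negative curvature, and their finite covers, are \emph{skew} ($\R$-covered and not suspensions).

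\begin{theorem}[Barbot \cite{Ba}, Fenley \cite{Fe}; see also \cite{BI,BM}]\label{skew}
Let $\varphi$ be a skew Anosov flow with orientable foliations.
\begin{enumerate}
\item Fried surgery gives another skew flow for all $j$ of one sign. This sign depends only on the handedness of $\varphi$.
\item If two oriented periodic orbits are freely homotopic, then one is taken to the other by a self orbit equivalence that preserves the flow direction and is homotopic to the identity.
\end{enumerate}
\end{theorem}

\subsection{Convex surfaces}
We use the standard theory of convex surfaces in a tight contact manifold \cite{Gi,H1,H2,HKM}, including Legendrian realization, flexibility and edge rounding. A convex sphere has connected dividing set, and no other closed convex surface has a contractible dividing curve. A tight structure on a ball is determined by its boundary \cite{El}.

Suppose that a curve on a convex surface bounds a disk on one side, and that the curve has been Legendrian realized and the disk made convex. The dividing set of the disk is a system of disjoint \emph{chords}. Their endpoints alternate with the points where the curve meets the dividing set $\Gamma$ of the surface. A chord is \emph{outermost} if it cuts off exactly one of these points.

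A \emph{bypass} is attached along an arc that meets $\Gamma$ three times. Attaching it isotopes the surface and changes $\Gamma$ only near the arc, so that a slight extension of the arc meets the new dividing set once. We use three facts.
\begin{enumerate}
\item[(B1)] If a disk as above has at least two chords, then each outermost chord gives a bypass. Its attaching arc passes through the point cut off and the two neighbors of that point.
\item[(B2)] A bypass persists under an isotopy of its attaching arc through attaching arcs.
\item[(B3)] On the boundary of a tight ball, if attaching a bypass from the inside along a given arc would leave the dividing set connected, then that bypass exists.
\end{enumerate}
The next lemma is read off from the local picture of a bypass attachment.

\begin{lemma}\label{turn}
Suppose that the first and third points of an attaching arc $a$ are joined by an arc $b\subset\Gamma$ whose interior misses $a$, and which leaves and returns on opposite sides of $a$. Then attaching a bypass along $a$ either applies the Dehn twist about $a\cup b$ that removes the turn $b$, or creates a dividing curve parallel to $a\cup b$. Which case occurs depends only on the handedness of the turn, seen from the side of the bypass.\qed
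\end{lemma}

Our model for a negatively twisted Legendrian arc is the $z$-axis in
\begin{equation}\label{model}
\big(\R^3,\ \ker(\cos z\,dx-\sin z\,dy)\big).
\end{equation}
On a vertical surface, the dividing set consists of the points where the horizontal normal lies in the contact plane. In terms of the \emph{height} $z/\pi$, a dividing curve therefore descends by $1$ for each counterclockwise half turn of the normal. On a tube about the axis, the dividing set is a pair of helices that descend by $2$ in each turn. A bypass attached along a vertical arc from the outside of the tube removes one turn. At a rounded right-angled corner, a dividing curve descends by $1/2$; this is the edge rounding rule.

Finally, consider a tight solid torus whose boundary has $2m$ dividing curves, each meeting the meridian $p\ge1$ times. We use the following facts from \cite{H1} and \cite[Proposition 2.3]{HKM}.
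\begin{enumerate}
\item[(T1)] If $m=1$, there are at most $p$ such structures with given boundary.
\item[(T2)] In general, the solid torus is the union of one with two dividing curves and a non-rotative collar. The collar is determined by the dividing set of a convex annulus whose boundary meets each dividing curve once. This dividing set consists of two spanning arcs and $m-1$ arcs parallel to the outer boundary.
\end{enumerate}

\subsection{Hyperbolic Dehn filling}
We use the following standard facts.
\begin{enumerate}
\item[(H1)] Every infinite sequence of distinct closed hyperbolic 3-manifolds of volume at most $V$ has a subsequence consisting of fillings of one cusped manifold $N$, with $\vol(N)\le V$, along slopes $\mu_i$ whose lengths all tend to infinity \cite{Th}. Long fillings of $N$ are hyperbolic, and their systoles are comparable to $\min_i|\mu_i|^{-2}$, with constants depending on $N$ \cite{NZ}.
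\item[(H2)] A finite-volume hyperbolic 3-manifold $N$ is obtained by filling some boundary tori of a compact manifold that has a triangulation with at most $C\vol(N)$ tetrahedra \cite{Th,KR}. In particular $N$ has at most $C\vol(N)$ cusps. Conversely, a hyperbolic filling of a manifold with $t$ tetrahedra has volume at most $Ct$.
\item[(H3)] Filling a cusp along a slope of length greater than $6$ gives a hyperbolic manifold (\cite{Ag,La} and geometrization). On a maximal cusp every slope has length at least $1$.
\item[(H4)] The group $\Out(\pi_1N)$ has order at most $C\vol(N)$, by Mostow rigidity and the lower bound for the volume of a hyperbolic orbifold.
\end{enumerate}
Here and below, $C$ denotes an absolute constant that may change from line to line.

\section{Normalization}\label{sec:normal}

In this section we associate an approximate normal surface to a tight contact structure on a long filling.

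From here through Section \ref{sec:count}, we fix a compact manifold $N$ with hyperbolic interior. Its boundary tori $T_1,\dots,T_r$ are identified with small horospherical cross-sections. Constants in the notation $O(\cdot)$ depend only on $N$. Let $M=N\cup V_1\cup\dots\cup V_r$ be the filling with meridians $\mu_i$, all of which we assume to be long. Set
\[L=\max_i|\mu_i|,\qquad \Pi=\prod_i|\mu_i|.\]
Let $\xi$ be a tight contact structure on $M$. After reversing orientation if necessary, it is positive.

Truncate the Epstein--Penner decomposition \cite{EP} of the interior of $N$ into convex ideal polyhedra. The boundary of a truncated polyhedron consists of \emph{faces}, which are the truncated original faces, and of \emph{cusp polygons}. The cusp polygons are convex Euclidean polygons and they tile the $T_i$. The edges are \emph{long edges} and \emph{cusp edges}.

A \emph{disk type} is a normal isotopy class of simple closed curves on the boundary of a truncated polyhedron that cross at least one edge, and cross each edge at most once. There are finitely many. A type is \emph{peripheral} if it encircles one cusp polygon. There is one \emph{matching equation} for each type of arc in each face. A nonnegative integer solution supported on pairwise disjoint types is realized by a properly embedded \emph{normal surface} in $N$.

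Let $H$ be the union of the $V_i$ and of 1-handles along the long edges, and let $\Sigma=\partial H$. Each face $f$ gives a disk $D_f$ outside $H$. Its boundary is made of \emph{long sides}, which run along the handles, and \emph{cusp sides}. These disks cut the complement of $H$ into balls, one for each polyhedron.

\subsection*{Step 1: The cores}
Choose longitudes $\lambda_i$ with $|\lambda_i|\le|\mu_i|$. Approximate the cores of the $V_i$ by Legendrian curves and stabilize them. With suitable orientations of $\lambda_i$ and $\mu_i$, this isotopes $\xi$ so that $T_i$ is convex, with two dividing curves in the class
\[\gamma_i=\lambda_i-\tau_i\mu_i,\qquad \tau_i\ge3.\]
Among all such positions choose one with $\sum\tau_i$ minimal. Note that $|\gamma_i|\ge2|\mu_i|$.

We take the dividing set $\Gamma_i$ of $T_i$ to be a pair of evenly spaced closed geodesics, modified by small finger moves so that it passes through the vertices of the tiling.

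\subsection*{Step 2: The edges}
Approximate the long edges by Legendrian arcs with endpoints on the $\Gamma_i$, and take their standard neighborhoods as the handles of $H$. After stabilizing the arcs, the dividing set $\Gamma$ of $\Sigma$ consists of the $\Gamma_i$ and, on the handle along each long edge $e$, a pair of helices as in \eqref{model} making $n_e\ge1$ turns. We fix the pattern at the feet of the handles in advance, so that it meets the sides $O(1)$ times. Among all positions of $\xi$ with a dividing set of this form, choose one with $\sum n_e$ minimal.

On a long side, call the $2n_e$ points of the helices \emph{regular}. On a cusp side in $T_i$ with $\tau_i>3$, call the points of $\Gamma$ regular, except for the boundedly many near its ends that are affected by the fingers. If $\tau_i=3$, no point on $T_i$ is regular. The regular points on each side are consecutive, and there are $O(L)$ other points in total.

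\begin{lemma}\label{nobypass}
There is no bypass outside $H$ whose attaching arc runs parallel to a side through three consecutive regular points.
\end{lemma}

\begin{proof}
On a long side, the first and third points are joined by one turn of a helix. By Lemma \ref{turn}, a bypass either lowers $n_e$ or creates a dividing curve that bounds a disk in the handle. These contradict minimality and tightness, respectively.

On a cusp side, the bypass is also a bypass for $T_i$, disjoint from the other solid tori, and we may undo the fingers. The attaching arc is a straight segment with displacement vector $d$ of length $O(1)$. It joins consecutive lifts to $\R^2$ of one dividing curve. Since $\mu_i$ and $\gamma_i$ have intersection number $\pm1$, these lifts differ by $\pm\mu_i$. So for one choice of sign, $\pm\mu_i-d$ is parallel to $\gamma_i$. Its length is at most $|\mu_i|+O(1)<|\gamma_i|$.

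Thus Lemma \ref{turn} applies, with $a\cup b$ a meridian. Either the new dividing curves have class $\gamma_i+\mu_i$, which lowers $\tau_i>3$, or there is a meridional dividing curve. Both are impossible.
\end{proof}

\subsection*{Step 3: The faces}
Legendrian realize the curves $\partial D_f$ and make the disks $D_f$ convex. Call an endpoint of a chord regular if it lies between two regular points of one side.

No chord joins two regular endpoints on the same side. Such a chord would enclose or equal an outermost one, and (B1) would contradict Lemma \ref{nobypass}. So all but $O(L)$ chords join regular endpoints on two different sides. Those joining two given sides form a family of parallel chords with consecutive endpoints. We call such a family a \emph{band}. In the same way, all but $O(L)$ of the arcs of $\Gamma$ in the cusp polygons fall into $O(1)$ bands of straight parallel arcs.

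\subsection*{Step 4: The polyhedra}
Let $B$ be one of the complementary balls, with its corners rounded. Its dividing set $\Gamma_B$ is connected. Each long edge of the polyhedron gives a strip in $\partial B\cap\Sigma$. By the \emph{edges} of $B$ we mean the midlines of these strips, together with the cusp sides pushed slightly into the cusp polygons. We number the regular points on each edge consecutively.

\begin{lemma}\label{return}
Suppose that an arc $b\subset\Gamma_B$ joins regular points $y,y'$ of one edge, and does not meet that edge otherwise. Then $|y-y'|\le3$. If $b$ leaves and returns on opposite sides of the edge, then $|y-y'|=2$, and $b$ has the same handedness, seen from outside $B$, as the helices on a handle seen from outside the handle.
\end{lemma}

\begin{proof}
Close up $b$ along the edge, and push $b$ off $\Gamma_B$. We get a simple closed curve that meets $\Gamma_B$ only in $h$ consecutive regular points of the edge. Here $h=|y-y'|$ if $b$ returns on the opposite side, and $h=|y-y'|-1$ otherwise. The number $h$ is even.

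Suppose that $h\ge4$. The curve bounds a convex disk in $B$ with at least two outermost chords. These cut off points that are not adjacent on the curve. So one of them cuts off a point other than the first and the last, and (B1) contradicts Lemma \ref{nobypass}. Hence $h\le2$.

If $b$ returns on the opposite side, we have $|y-y'|=2$. Suppose that its handedness were opposite to that of the helices. Then a bypass attached from inside $B$ along $[y,y']$ would act by a Dehn twist, as a bypass attached from outside a handle does. This leaves $\Gamma_B$ connected. So the bypass exists by (B3), again contradicting Lemma \ref{nobypass}.
\end{proof}

\begin{prop}\label{weights}
There are nonnegative integers $w_\delta$, indexed by the disk types, with the following properties.
\begin{enumerate}
\item If $w_\delta>0$, the boundary of the corresponding ball contains an annulus of type $\delta$ that meets each of its edges in $w_\delta+O(1)$ consecutive regular points. In it the dividing curve follows bands and spirals, moving by two points in each turn, with the handedness of Lemma \ref{return}.
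\item These annuli are disjoint, and they contain all but $O(L)$ of the points of the dividing sets on the edges.
\end{enumerate}
In particular, the types in the support of $w$ are pairwise disjoint, and $w$ satisfies the matching equations up to an error $O(L)$.
\end{prop}

\begin{proof}
Let $B$ have $q$ edges. For all but $O(L)$ points $x$ of $\Gamma_B$ on the edges, the strand through $x$ stays in bands for $q$ steps in both directions. Within $q$ steps it meets some edge twice. Take a shortest segment of it with both ends $y,y'$ on one edge.

There are $O(1)$ possibilities for the sequence of bands used by this segment. For each of them, $y$ ranges over an interval and the map $y\mapsto y'$ is a reflection or a translation. By Lemma \ref{return}, a reflection can occur only for $O(1)$ values of $y$, which we discard. In the case of a translation, the segment closes up to a disk type $\delta$, and it has the displacement and handedness given by Lemma \ref{return}.

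Discard also the points $y$ within $10q$ of an end of their interval. For the remaining $y$, the strand follows $\delta$ for at least $q$ turns in both directions. So $x$ lies on this spiral, and the strand through any point of the spiral determines $\delta$. Hence the spirals of different types fill disjoint annuli. Let $w_\delta$ be the width of the annulus of type $\delta$, or $0$ if there is none. We have discarded $O(L)$ points in all.

Each side of a matching equation counts, up to $O(L)$, the chords in one band of one face. This gives the last statement.
\end{proof}

\section{An Index Formula}\label{sec:index}

Say that a normal surface is \emph{carried} if it uses only disk types in the support of $w$. In this section we compute the Euler characteristic of a carried surface from its boundary.

Each boundary arc of a carried surface $S$ is normally isotopic to a straight arc of some $\Gamma_i$. Orient it in the direction of $\gamma_i$. All these arcs cross a given cusp edge in the same direction, so this orients $\partial S$. Let $\partial_iS\in H_1(T_i)$ be the class of $\partial S\cap T_i$. Let $\eta_i$ be an affine function on the universal cover of $T_i$ whose integer level sets are the lifts of the two geodesics of Step 1.

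\begin{lemma}\label{essential}
Every boundary curve of a carried surface is essential in its torus.
\end{lemma}

\begin{proof}
Otherwise the curve lifts to the boundary of a disk $\Delta$ in the plane. After changing the sign of $\eta_i$ if necessary, $\eta_i$ increases along a cusp edge wherever that edge enters $\Delta$. The cusp polygons are convex, so from every vertex there is an edge along which $\eta_i$ increases. Starting at a point of entry, we can therefore follow an infinite increasing edge path that never leaves $\Delta$. This is impossible, since $\Delta$ is compact.
\end{proof}

\begin{prop}\label{index}
Every carried surface $S$ satisfies
\[\chi(S)=\pm\sum_i\langle\partial_iS,\gamma_i\rangle,\]
where $\langle\cdot,\cdot\rangle$ is the intersection form on $\partial N$.
\end{prop}

\begin{proof}
After doubling its weights, we may assume that $S$ is cooriented. Regard the coorientation as pointing up. Let $S$ have $n_2$ disks, $n_1$ arcs in faces and $n_0$ vertices on long edges. The boundary vertices and boundary arcs are equal in number, so $\chi(S)=n_0-n_1+n_2$.

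At each vertex of $S$ choose a height function that increases upward. On a long edge, use the height in the model \eqref{model} for the handle. On a cusp edge, use a branch of $\pm\eta_i$. In both cases, consecutive regular points of a side differ in height by $1$.

For each disk of $S$, follow the dividing curve once around the corresponding spiral, counterclockwise as seen from above. By Proposition \ref{weights}, the height changes by $-2$. The sum of these changes is $-2n_2$. We compute the same sum in a second way, dividing each turn into four kinds of pieces.

\emph{Faces.} Crossing a face changes the height by a constant that depends only on the arc of $S$, since all chords of a band are parallel. Each arc is traversed twice, in opposite directions. These terms cancel.

\emph{Corners.} Each passage between a face and $\Sigma$ contributes $-1/2$, by edge rounding. Each arc in a face has two ends and lies on two disks. The total is $-2n_1$.

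\emph{Strips.} A strip is traversed clockwise about its handle, and the strips at one vertex of $S$ make up one full turn. The total is $+2n_0$.

\emph{Cusp polygons.} The function $\eta_i$ is constant along the dividing curve, so the only contribution comes from changes of branch. Along a boundary curve $c$ of $S$, these add up to the change of $\pm\eta_i$ around $c$, which is $\pm\langle c,2\gamma_i\rangle$. Reversing the coorientation reverses both the height function and the direction of travel. So, with $c$ oriented as above, the sign is the same for all $c$.

Therefore $-2n_2=-2n_1+2n_0\pm2\sum_i\langle\partial_iS,\gamma_i\rangle$.
\end{proof}

\section{Bounding the Weights}\label{sec:weights}

In this section we show that only the peripheral part of $w$ can be larger than a polynomial in the slopes. Let $P_i$ be the normal torus made of the peripheral disks at $T_i$.

For each possible support, fix a finite set of connected normal surfaces that generates the cone of nonnegative solutions of the matching equations. We call these surfaces \emph{generators}. They form a finite list that depends only on $N$.

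\begin{lemma}\label{generators}
Every carried generator $S$ other than the $P_i$ has $\chi(S)<0$.
\end{lemma}

\begin{proof}
Suppose first that $S$ is closed. We use combinatorial area, as in \cite{La}. Define the area of a disk to be the sum of the exterior dihedral angles of the edges it crosses, minus $2\pi$. The areas add up to $-2\pi\chi(S)$.

By Rivin's theorem \cite{Ri}, a simple circuit in the dual graph of a convex ideal polyhedron has exterior angle sum at least $2\pi$, with equality only if it encircles a vertex. The boundary of a disk of $S$ is a union of simple circuits without common edges. So every disk has nonnegative area, and only peripheral disks have area zero. The claim follows in this case.

Suppose now that $S$ has boundary and $\chi(S)\ge0$. By Lemma \ref{essential}, $S$ is not a disk, since $\partial N$ is incompressible. So $S$ or its double is a $\pi_1$-injective annulus. Since $N$ is hyperbolic, this annulus is boundary parallel, and its two boundary curves lie on the same $T_i$.

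Both curves are oriented by the direction of $\gamma_i$, so they cross each cusp edge in the same direction. They are parallel, and an essential curve has nonzero algebraic intersection with some closed edge path. If their classes were opposite, the annulus between them would be entered by every cusp edge that crosses its boundary in the direction of increasing $\eta_i$, or by every such edge in the direction of decreasing $\eta_i$. Assume the former. As in Lemma \ref{essential}, an increasing edge path would then be trapped in a lift of the annulus, which is a strip in the plane with two boundary lines of one slope $c$. Both lines are crossed in the increasing direction by edges entering the strip, so the trapped paths are asymptotic to $c$.

To treat this case and the coherent one together, we use the disk types themselves. Let $c$ be either boundary curve, with its orientation. All its arcs lie in bands of $\Gamma_i$, and it crosses cusp edges only in the direction in which $\Gamma_i$ does. Choose a closed edge path $\ell$ on $T_i$ along which $\eta_i$ is strictly increasing, and another closed edge path $\ell'$ along which it is nondecreasing, that are independent in homology. Such paths exist: for each unit vector $u$ close to the gradient of $\eta_i$, following at each vertex an edge that increases both $\eta_i$ and $\langle u,\cdot\rangle$ gives a closed path, and the leftmost and rightmost increasing paths are independent because the tiling is by convex polygons. Every crossing of $c$ with $\ell$ or $\ell'$ has the same sign. As $c$ is essential, it crosses at least one of them. So the two boundary curves have intersection numbers of the same sign with $\ell+\ell'$, and their classes are equal, not opposite.

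Proposition \ref{index} now gives $\langle c,\gamma_i\rangle=0$, so $c=\pm\gamma_i$. But $c$ has bounded length, since there are finitely many generators, whereas $|\gamma_i|\ge2|\mu_i|$ is large.
\end{proof}

\begin{lemma}\label{nomeridian}
Let $S$ be a carried surface with $\partial_iS=-y_i\mu_i$ and $y_i\ge0$ for all $i$. Then $S$ is a union of copies of the $P_i$.
\end{lemma}

\begin{proof}
Write $S$ as a nonnegative combination of generators, and let $s$ be the sum of the coefficients of those other than the $P_i$. Lemma \ref{generators} gives $s\le|\chi(S)|$, and Proposition \ref{index} gives $|\chi(S)|\le\sum y_i$. The generators have boundary of bounded length, so
\[\sum_iy_i|\mu_i|=O(s)=O\Big(\sum_iy_i\Big).\]
All $\mu_i$ are long, so all $y_i$ vanish. Hence $s=0$.
\end{proof}

\begin{prop}\label{bounded}
There are real numbers $\kappa_i\ge0$ such that every coordinate of $w-\sum_i\kappa_iP_i$ is $O(L\Pi)$.
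\end{prop}

\begin{proof}
The class $\partial_iS$ is determined by the signed numbers of crossings of $\partial S$ with two fixed closed edge paths that form a basis of $H_1(T_i)$. This extends $\partial_i$ to a linear map, with bounded integer coefficients, on all vectors supported on the support of $w$. By Proposition \ref{weights},
\[\partial_iw=2\gamma_i+O(L)=-2\tau_i\mu_i+O(L).\]
This is also true when $\tau_i=3$, since then $\partial_iw=0$.

Let $A$ be the matrix of the matching equations. Consider the polyhedron of nonnegative vectors $(x,y)$, with $x$ supported on the support of $w$ and $y\in\R^r$, that satisfy
\[Ax=Aw,\qquad \partial_ix+y_i\mu_i=\partial_iw+2\tau_i\mu_i\quad(1\le i\le r).\]
It contains $(w,2\tau)$. The system has bounded size and integer coefficients, and its right-hand side is $O(L)$. The column of $y_i$ has entries $O(|\mu_i|)$, and all other entries are $O(1)$. By Cramer's rule, the vertices of the polyhedron have coordinates $O(L\Pi)$.

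The recession cone is rational. By Lemma \ref{nomeridian}, it is generated by those vectors $(P_i,0)$ for which $P_i$ is carried. Every point of the polyhedron is the sum of a convex combination of vertices and a vector in the recession cone.
\end{proof}

\section{Counting Contact Structures}\label{sec:count}

In this section we prove the upper bounds. By a \emph{Heegaard surface} of $N$ we mean a surface that bounds a handlebody on one side, and a compression body containing all of $\partial N$ on the other. Fix a metric on such a surface $F$. Let $\|F\|$ be the infimum of the length of its dividing set, over the contact structures on $M$ isotopic to $\xi$ for which $F$ is convex. Up to bounded factors, we may instead count intersections with the 1-skeleton of a fixed cell structure on $F$.

\subsection{A Heegaard surface with short dividing set}

\begin{lemma}\label{dual}
Let $F_0$ be the boundary of a regular neighborhood of the graph dual to the Epstein--Penner decomposition. Then $\|F_0\|=O(L\Pi)$.
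\end{lemma}

\begin{proof}
By Propositions \ref{weights} and \ref{bounded}, each disk $D_f$ contains, for each cusp side on $T_i$, a possibly empty family of $\kappa_i+O(L\Pi)$ parallel chords that cut off that side. There are $O(L\Pi)$ other chords.

Choose a point $z_f$ on a chord in, or bordering, the central region left by these families. Join it to each long side by an arc in the central region, so that the arcs form a star and meet the chords $O(L\Pi)$ times. If a long edge starts on $T_i$, then the arc to a long side along it ends $\kappa_i+O(L\Pi)$ points away from $T_i$. This estimate does not depend on the face. So the stars of adjacent faces can be joined across each strip by an arc that meets the dividing set $O(L\Pi)$ times.

Join the complementary balls to one another by contact 1-handles that pass through the disks $D_f$ at the points $z_f$. The boundary of the result is a convex copy of $F_0$. Its dividing set is obtained from the curves $\Gamma_B$ by joining them along the new handles.

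The arcs just constructed close up to curves that encircle the long edges. Together with the cocore circles of the new handles, they form the 1-skeleton of a cell structure on $F_0$ that does not depend on $\xi$. The dividing set meets it $O(L\Pi)$ times.
\end{proof}

\begin{lemma}\label{transfer}
Every fixed Heegaard surface $F$ of $N$ satisfies $\|F\|=O(L\Pi)$.
\end{lemma}

\begin{proof}
By the Reidemeister--Singer theorem, $F$ and $F_0$ have a common stabilization in $N$. So it suffices to compare a surface $F$ with a stabilization $F^+$.

To pass from $F$ to $F^+$, move the dividing set through a fixed point by a finger move, and attach a standard contact 1-handle in a Darboux ball there. This gives $\|F^+\|=O(\|F\|)$.

Conversely, $F$ is obtained by compressing $F^+$ along a fixed disk with non-separating boundary. Arrange that this boundary meets the dividing set, and does so $O(\|F^+\|)$ times. Make the disk convex, compress, and round the corners. The new dividing set consists of the old one and two copies of the chords. Each chord can be drawn with bounded length, so $\|F\|=O(\|F^+\|)$.
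\end{proof}

\subsection{The count}
Take the triangulated manifold given by (H2), and cone off its boundary tori. Let $F$ be the boundary of a regular neighborhood of the dual graph. It is a Heegaard surface of $N$.

The triangles give disks on the inside of $F$, and the edges give disks on the outside. We call all of these the \emph{cutting disks}. Their boundaries form the 1-skeleton $\Theta$ of a cell structure on $F$ with $E\le C\vol(N)$ edges. The complement in $M$ of $F$ and the cutting disks consists of balls and solid tori. Each solid torus is either filled in $N$ or isotopic to one of the $V_i$. So its meridian is represented by a closed edge path of length $O(L)$.

\begin{prop}\label{count}
Let $W\ge E$, and suppose that the meridians are represented by closed edge paths of length at most $W$. There are at most $W^{CE}$ isotopy classes of positive tight contact structures on $M$ for which $F$ can be made convex, with a dividing set that crosses every edge of $\Theta$ and meets $\Theta$ at most $W$ times.
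\end{prop}

\begin{proof}
For each such class, choose a position that minimizes $|\Gamma\cap\Theta|$ subject to $\Gamma$ crossing every edge. There is then no bypass, on either side of $F$, attached along an arc in the interior of an edge. Indeed, attaching it would replace three crossings by one.

We will use the following elementary bound. A system of disjoint chords on $n$ points with at most $s$ outermost chords consists of at most $2s$ parallel families. Each family is specified by three integers. So there are at most $(2n)^{6s}$ such systems.

\emph{The surface and the cutting disks.} In a cell of $F$, an outermost arc of $\Gamma$ either cuts off a vertex or forms a bigon with an edge. In the second case, minimality implies that the edge has exactly two crossings. So the cells contain at most $CE$ outermost arcs in total.

Since $\Gamma$ crosses every edge, we can Legendrian realize the boundaries of the cutting disks, working separately on the two sides of an invariant neighborhood of $F$. Make the disks convex. By (B1), if a disk has more than one chord, then an outermost chord cuts off the first or the last point of some edge. So these disks also contain at most $CE$ outermost chords.

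There are therefore at most $W^{CE}$ possibilities for $\Gamma$, its signs, and the chords of the cutting disks. By flexibility and uniqueness on the ball, these data determine the contact structure outside the solid tori, up to isotopy.

\emph{The solid tori.} Let $U$ be one of the solid tori, with its corners rounded. Its boundary is a union of cells of $F$ and copies of cutting disks. Let $E_U$ be the number of edges of this cell structure, so that $\sum_UE_U\le CE$. There are $2m\le2W$ dividing curves on $\partial U$, and each has algebraic intersection $p\le2W^2$ with the meridian. If $m=1$, then (T1) bounds the number of structures on $U$ by $p$.

Suppose that $m\ge2$. The edges and the dividing curves cut $\partial U$ into regions. By the bounds on outermost arcs, all but $CE_U$ of the regions are rectangles that lie between two parallel dividing arcs and contain no vertex. Call an annulus between consecutive dividing curves \emph{plain} if it consists entirely of such rectangles. At most $CE_U$ annuli are not plain. Every segment of an edge in a plain annulus crosses that annulus.

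Apply (T2). By the argument of (B1), an outermost arc on the annulus in the collar gives a bypass in $U$. It is attached along an arc that meets three consecutive, distinct dividing curves. Suppose that both annuli adjacent to the middle curve were plain. Then some edge would cross these three curves consecutively, and by (B2) we could slide the bypass onto that edge. This contradicts minimality.

So the annulus in the collar has at most $CE_U$ outermost arcs. The twisting of its two spanning arcs can be absorbed by rotating the inner solid torus. There are thus at most $W^{CE_U}$ possibilities for the collar, and at most $p$ for the inner solid torus. Multiplying over all $U$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filling}]
By Lemma \ref{transfer}, Proposition \ref{count} applies to every positive tight structure on $M$, with one value $W=O(L\Pi)=O(\Pi^2)$. Since $E\le C\vol(N)$, there are at most $K\Pi^{C\vol(N)}$ such structures. The same is true with the opposite orientation.
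\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We start with tight contact structures. Suppose that no constant $K$ works for some $V$. Each closed hyperbolic manifold has finitely many tight structures \cite{CGH}, so there is an infinite sequence of distinct manifolds along which the required $K$ tends to infinity.

By (H1) we may assume that they are long fillings of one manifold $N$ with $\vol(N)\le V$, and that $|\mu_i|=O(\sys(M)^{-1/2})$. Since $N$ has at most $CV$ cusps, $\Pi=O(\sys(M)^{-CV})$. Theorem \ref{filling} then bounds the number of tight structures by $O(\sys(M)^{-CV^2})$, a contradiction.

The invariant foliations of an Anosov flow on $M$ become orientable in a cover $M'$ of degree at most two. By (H2), the number of such covers is bounded in terms of $V$. Each has volume at most $2V$ and systole at least $\sys(M)$. By Theorems \ref{BCthm} and \ref{cover}, the flow is determined by $M'$ and a pair of tight contact structures on $M'$. The bound for flows follows.
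\end{proof}

\section{Manifolds with Many Flows}\label{sec:examples}

In this section we prove Theorem \ref{main}(2) and Theorem \ref{tets}. We construct many fiberwise covers of one geodesic flow, each with a distinguished periodic orbit. We then show that these orbits have few knot types, and perform surgery on them.

\subsection*{Step 1: The orbifolds}
Fix a closed hyperbolic surface of genus two. On it, fix a closed geodesic that is primitive in homology and whose complementary regions are disks. Choose a homomorphism from the fundamental group to $\Z$ that takes the value $1$ on this geodesic.

For large $g$, let $F$ be the associated cyclic cover of degree $g-1$. It has genus $g$. The preimage $c$ of the geodesic is connected and is primitive in $H_1(F)$. As a graph, it has at most $Cg$ vertices, of valence at most $C$. Its complement consists of at least $g-1$ disks, each with at most $C$ sides.

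Choose $1\le m\le g-1$ and pairwise coprime integers $p_1,\dots,p_m\ge3$. In $m$ different complementary disks, insert cone points of these orders. We do this keeping the curvature negative, and changing the metric only in small disks that miss $c$. It suffices to use a metric $d\rho^2+f(\rho)^2d\theta^2$ with $f''>0$ and $f'(0)=1/p_j$. Call the resulting orbifold $Q$. The same construction can insert cusps instead of cone points; call that surface $Q^0$.

The curve $c$ is a closed geodesic in $Q$ and in $Q^0$. We write $\dot c$ for the corresponding orbit of the geodesic flow.

\subsection*{Step 2: The covers}
The group $\pi_1(T^1Q)$ has generators $a_1,b_1,\dots,a_g,b_g,x_1,\dots,x_m$ and a central generator $h$, the fiber, with relations
\[x_j^{p_j}=h,\qquad \prod_i[a_i,b_i]\prod_jx_j=h^{2g-2+m}.\]
Set
\[k=-\chi(Q)\,p_1\cdots p_m=\Big(2g-2+m-\sum_j\frac1{p_j}\Big)p_1\cdots p_m .\]
This integer is coprime to every $p_j$, and $k\ge p_1\cdots p_m$. The assignment $h\mapsto1$, $x_j\mapsto p_j^{-1}$, with arbitrary values on the $a_i$ and $b_i$, defines a homomorphism $v\colon\pi_1(T^1Q)\to\Z/k$. Since $c$ is primitive in homology, exactly $k^{2g-1}$ of these homomorphisms satisfy $v(\dot c)=0$. We consider only these.

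Each $v$ defines a fiberwise cover $Y_v\to T^1Q$. The lift $\psi_v$ of the geodesic flow is a skew Anosov flow with orientable foliations. It has a periodic orbit $K_v$ that maps homeomorphically to $\dot c$. The manifold $Y_v$ is Seifert fibered over $Q$. Its Seifert invariant at the $j$th cone point is $\pm k^{-1}$ modulo $p_j$, independently of $v$. The fibers are transverse to the stable foliation, so the stable framing of $K_v$ is its framing by the fibers.

\subsection*{Step 3: Few knot types}

\begin{lemma}\label{types}
The pairs $(Y_v,K_v)$ fall into at most $C^g$ classes, up to homeomorphisms that cover the identity of $Q$ and preserve the orientation of the fibers.

The exterior of $K_v$ and the singular fibers belongs to a finite list of manifolds that depends only on $g$. Each of them has a triangulation with at most $Cg$ tetrahedra. In a fixed basis, the $j$th singular fiber is filled along the slope $(p_j,p_je_j)$, where $e_j$ is rational and $|e_j|\le C$.
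\end{lemma}

\begin{proof}
Over the graph $c$, choose a section of $Y_v$ that misses $K_v$. This is possible because $K_v$ has only one point in each fiber over the interior of an edge. Extend the section over a ribbon neighborhood $U$ of $c$. The part of $Y_v$ over $U$ becomes $U\times\R/\Z$, with $K_v\subset U\times(0,1)$. Up to vertical isotopy, $K_v$ is determined by the order of its strands over each vertex. This gives at most $C^g$ possibilities.

Over a complementary disk $R$, the fibration is determined by its rational Euler number $e_R$ relative to the section. The fractional part of $e_R$ is given by the Seifert invariant, so it does not depend on $v$.

Pull back the Levi-Civita connection to $Y_v$. The number $e_R$ is the sum of a curvature integral over $R$ and the winding of the section along $\partial R$ relative to parallel transport. The curvature integral is bounded, by the Gauss--Bonnet theorem. The knot $K_v$ is horizontal and the section avoids it, so the winding along each edge is at most one turn. Hence $|e_R|\le C$, and there are at most $C^g$ possibilities for all the $e_R$.

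The exterior is thus assembled from at most $Cg$ pieces drawn from a fixed finite list.
\end{proof}

Fix a class that contains at least $k^{2g-1}/C^g$ of the pairs, and identify these pairs with one pair $(Y,K)$. Let $X=Y\setminus K$, and let $X^0$ be the complement in $X$ of the singular fibers. Then $X^0$ is the complement of a lift of $\dot c$ in a fiberwise cover of $T^1Q^0$.

\subsection*{Step 4: Hyperbolicity}
Results like the next one appear in \cite{FH,CR}. We include the argument for our setting.

\begin{lemma}\label{hyp}
The manifolds $X$ and $X^0$ are hyperbolic.
\end{lemma}

\begin{proof}
We treat both at once, writing $Y$ for the ambient fiberwise cover and $X=Y\setminus K$. The universal cover of $Y$ is $\R^2\times\R$, with the orbits as vertical lines. The preimage of $X$ is the product of a punctured plane with $\R$. So $X$ is irreducible, and the kernel of $\pi_1X\to\pi_1Y$ is free. Let $T\subset X$ be an incompressible torus.

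Suppose that $T$ is incompressible in $Y$. Then it is isotopic to a vertical torus over a curve of infinite order in the base. If that curve is not peripheral, its geodesic representative crosses $c$, since each complementary disk has at most one cone point or cusp. In that case $K$ must meet $T$, which is false. So $T$ cuts off a cusp of $Y$. This cusp cannot contain $K$, and $T$ is peripheral in $X$.

Suppose that $T$ is compressible in $Y$. It does not lie in a ball, since $\pi_1T$ does not embed in a free group. So it bounds a solid torus, which must contain $K$. As $K$ is not a proper power in $\pi_1Y$, it generates the fundamental group of that solid torus. The solid torus therefore lifts to the cover of $Y$ corresponding to $K$.

This cover is a line bundle over an annulus, and the closed lift of $K$ is a section over the core geodesic. So the complement of this lift is $T^2\times\R$. The lift of $T$ separates its two ends, and is therefore isotopic to a level torus. Hence $T$ is peripheral in $X$.

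An atoroidal Seifert fibered manifold with boundary has first Betti number at most $3$, whereas $b_1(X)\ge2g$. Thurston's hyperbolization theorem now applies.
\end{proof}

\subsection*{Step 5: Surgery}
Let $j$ have the sign given by Theorem \ref{skew}(1), and let $M$ be the filling of $X$ along $m_K+jd_K$. Each $v$ in our class gives a skew Anosov flow $\varphi_v$ on $M$, and the core $K^*$ of the filling is an orbit of all of them.

\begin{prop}\label{distinct}
If $M$ is hyperbolic, the flows $\varphi_v$ represent at least $k^{2g-1}/C^g$ orbit equivalence classes.
\end{prop}

\begin{proof}
Let $\mathcal P_v$ be the set of conjugacy classes in $\pi_1Y$ of the closed orbits of $\psi_v$, including multiples. We first show that $\mathcal P_v$ determines $v$. Its image in the orbifold group of $Q$ consists of the closed geodesics $\delta$ with $v(\dot\delta)=0$. If $v'\ne v$, then $v'$ is nonzero on $\ker v=\pi_1Y_v$, because $v(h)=v'(h)=1$. The closed orbits of the transitive flow $\psi_v$ generate $H_1(Y_v)$. So some closed geodesic has $v(\dot\delta)=0\ne v'(\dot\delta)$.

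Now suppose that $\varphi_v$ and $\varphi_{v'}$ are orbit equivalent by a homeomorphism that preserves the flow direction and is homotopic to the identity. By Theorem \ref{skew}(2), we may assume that it preserves $K^*$. It then restricts to a homeomorphism of $X$ that takes orbits of $\psi_v$ to orbits of $\psi_{v'}$.

This homeomorphism preserves orientation, the meridian of $K^*$, and the oriented stable longitude. So it acts trivially on the homology of the cusp of $K$, and it preserves $m_K$. It therefore induces an outer automorphism of $\pi_1Y$ that takes $\mathcal P_v$ to $\mathcal P_{v'}$. For a given $v$, this leaves at most $|\Out(\pi_1X)|$ possibilities for $v'$.

Allowing arbitrary homotopy classes and both directions, each orbit equivalence class contains $\varphi_v$ for at most $2\,|\Out(\pi_1M)|\,|\Out(\pi_1X)|$ values of $v$. Both $M$ and $X$ are fillings of $X^0$. By Lemma \ref{types}, (H2) and (H4), this number is at most $Cg^2$.
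\end{proof}

We can choose $1\le|j|\le14$, of the required sign, so that $m_K+jd_K$ has length greater than $6$ on a maximal cusp. Indeed, the slopes with $|j|=1$ and $|j|=14$ differ by $13d_K$, which has length at least $13$. This choice can be made for $X$ or for $X^0$.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Fix $g$ and take $m=g-1$. For large $p$, let $p_1,\dots,p_m$ be distinct primes between $p$ and $2p$. By Lemma \ref{types}, we obtain the same manifold $X^0$, with the same bases on its cusps, for infinitely many $p$. Choose $j$ for $X^0$ as above. By (H3), filling the cusp of $K$ gives a hyperbolic manifold $N$ with $m$ cusps, and $\vol(N)\le Cg$.

The manifold $M$ is a filling of $N$ along slopes whose lengths are comparable to $p$, with constants depending on $g$. By (H1), for large $p$ it is hyperbolic, with $\vol(M)\le Cg$ and with systole comparable to $p^{-2}$. Since $k\ge p^{g-1}$, Proposition \ref{distinct} gives at least
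\[p^{(g-1)(2g-1)}/C^g\]
flows. For large $p$, this exceeds $\sys(M)^{-g^2/2}$. Given a large $V$, take the largest $g$ with $Cg\le V$.

These flows have orientable foliations. By Theorem \ref{BCthm}, the number of tight contact structures on $M$ is at least the square root of their number.
\end{proof}

In the notation of Theorem \ref{filling}, these fillings carry at least a constant times $(|\mu_1|\cdots|\mu_m|)^{g-1/2}$ tight contact structures. So the exponent in that theorem is also sharp, up to the value of $C$.

\begin{proof}[Proof of Theorem \ref{tets}]
Let $f_n$ be the Fibonacci numbers, and take $m=2$, $p_1=f_g$ and $p_2=f_{g+1}$. Choose $j$ for $X$, so that $M$ is hyperbolic. We have $k=2gf_gf_{g+1}-f_g-f_{g+1}\ge2^g$. By Proposition \ref{distinct}, $M$ carries at least $2^{g^2}$ flows when $g$ is large.

It remains to triangulate $M$. We have $k\equiv-f_{g-1}\pmod{f_g}$ and $k\equiv-f_g\pmod{f_{g+1}}$. By Cassini's identity, both residues have square $\pm1$. So the numbers $e_1,e_2$ of Lemma \ref{types} differ from $\pm f_{g-1}/f_g$ and $\pm f_g/f_{g+1}$ by bounded integers. Their partial quotients add up to at most $Cg$, so the singular fibers can be filled by layered solid tori with at most $Cg$ tetrahedra.

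The slope $m_K+jd_K$ has combinatorial length at most $Cg$, and filling it adds at most $Cg$ tetrahedra. Thus $M$ has a triangulation with at most $Cg$ tetrahedra.
\end{proof}

\end{document}
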